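\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Roman{assumption}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fro}[1]{\lVert#1\rVert_{\mathrm F}}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
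\newcommand{\eps}{\varepsilon}
\newcommand{\FBF}{\textup{\texttt{FBF}}}
\newcommand{\BRO}{\textup{\texttt{Broyden}}}
\newcommand{\ZOOM}{\textup{\texttt{Zoom}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title{\Large\sffamily\bfseries Superlinear convergence is generic for monotone inclusions,\\ with optimal exponent one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Superlinear convergence of Newton-type extensions of extragradient methods is usually derived from smoothness and nondegeneracy assumptions at the solution. We show that, for almost every right-hand side, no such assumption is needed. Consider $b\in F(z)+T(z)$ in $\R^d$, where $F$ is any monotone Lipschitz operator and $T$ is any maximally monotone operator. A safeguarded Broyden method converges for every solvable $b$, and it converges $R$-superlinearly for almost every $b$. There is also a universal rate. For each $a<1/2$, a randomized method that evaluates only $F$ and the resolvent of $T$ has residual at most $n^{-an}$ after $n$ oracle calls, for almost every $b$ and all large $n$. If $b$ is uniform on a ball of radius $\sigma$, then with probability $1-\delta$ this rate holds from an index that is polynomial in $d$, $1/\sigma$, $1/\delta$, and the distance to the solutions. No method attains an exponent $a>1/2$, even on scalar strongly monotone equations.
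\end{abstract}

\noindent\textbf{\textsf{Keywords.}} Monotone inclusions, superlinear convergence, quasi-Newton methods, smoothed analysis, oracle complexity

\noindent\textbf{\textsf{Mathematics subject classification 2020.}} 47H05, 47J25, 65K15, 65Y20, 90C53

\section{Introduction}
This paper is about the problem
\begin{equation}\label{eq:problem}
\text{find } z\in\R^d \text{ such that } b\in F(z)+T(z),
\end{equation}
where $F:\R^d\to\R^d$ is monotone and Lipschitz continuous, $T:\R^d\to2^{\R^d}$ is maximally monotone, and $b\in\R^d$. The choice $T=\partial g$ gives mixed variational inequalities, which cover composite convex minimization, convex-concave saddle-point problems, and monotone games. The vector $b$ is then a linear term in the objectives. In the primal-dual form of a convex program, it collects the cost vector and the right-hand sides of the constraints. The standard solvers are Korpelevich's extragradient method \cite{Kor}, for $T=\partial g$, and Tseng's forward-backward-forward method \cite{Tse}. Both use only $F$ and the resolvent of $T$. They need no further structure, but in general they converge sublinearly.

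Upadhyaya, Latafat, and Giselsson \cite{ULG} combine extragradient steps with user-chosen directions through a Lyapunov-based line search. Their methods are superlinearly convergent under the hypothesis that the directions are superlinear. The available sufficient conditions for this hypothesis ask for smoothness and nonsingularity of a residual mapping at the unknown solution. This leaves a basic question: does the structure of \eqref{eq:problem} by itself allow superlinear convergence, and at what rate? In the worst case it does not. Already for scalar strongly monotone Lipschitz equations, accuracy $\eps$ costs $\Omega(\log(1/\eps))$ evaluations \cite{SW}.

We show that the answer changes once a null set of right-hand sides is discarded, and we determine the best possible exponent. Let $\rho_n$ be the smallest residual found in $n$ oracle calls. The following holds for \emph{every} pair $(F,T)$.
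\begin{enumerate}
\item Broyden's directions, safeguarded by Tseng's method, give $\rho_n^{1/n}\to0$ for almost every solvable $b$ (Theorem~\ref{thm:broyden}).
\item For each $a<1/2$, a randomized finite-difference method gives $\rho_n\le n^{-an}$ for almost every solvable $b$ and all large $n$. For random $b$, the index from which this holds has a polynomial bound that involves no regularity modulus of $F$ or $T$ beyond the Lipschitz constant (Theorem~\ref{thm:zoom}).
\end{enumerate}
Both methods converge for all solvable $b$ (Theorem~\ref{thm:global}). Conversely, every method has $\rho_n\ge n^{-(1/2+o(1))n}$ for almost every $b$ on some strongly monotone problem (Theorem~\ref{thm:lower}). Thus, in the smoothed model of Spielman and Teng \cite{ST}, the leading term of the oracle complexity is
\[
2\,\frac{\log(1/\eps)}{\log\log(1/\eps)},
\]
in the sense that every constant above $2$ is attainable and no constant below $2$ is. The constant does not depend on the dimension or on the conditioning.

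The reason for the exponent is as follows. The averages of the Jacobian of a Lipschitz map over shrinking cubes form a bounded martingale. Over $n$ steps, its typical increment is therefore of order at most $n^{-1/2}$, and this is the contraction factor of a Newton step based on such an average. The principle that Lipschitz maps are nearly affine at most scales is classical; see Dorronsoro \cite{Dor}. Two issues arise in turning it into a complexity bound. First, the approximation holds only in mean square, so we randomize the query points. Second, the law of the solution can have a density that is exponentially large in $d$. We absorb this factor with an exponential inequality of John--Nirenberg type.

Other globalizations of fast directions for monotone and nonexpansive problems are given in \cite{SS,TP}. The superlinear theories that we know of rest on differentiability with additional control at the limit \cite{BDM,IK,LF,TP}, on semismoothness \cite{QS}, or on smoothness together with an error bound \cite{LW}. Explicit rates of the form $(C/n)^{n/2}$ are known for quasi-Newton methods on strongly convex or strongly monotone problems with Lipschitz Jacobians \cite{JM,JinM,RN}. Here essentially the same rate is obtained without differentiability or strong monotonicity, and in this generality it is optimal.

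Generic nondegeneracy under linear perturbations is known for smooth programs \cite{SR} and for semialgebraic problems \cite{DIL}. For monotone operators, differentiability almost everywhere is due to Mignot \cite{Mig}; see also \cite{AA}. These results are qualitative and give no bound on the number of evaluations. Average-case analyses of scalar root finding \cite{NRW} draw the function at random, whereas our upper bounds hold for every operator.

\subsection{Organization}
Section~\ref{sec:regular} introduces the residual and proves an error bound for random $b$. Section~\ref{sec:algs} presents the algorithms and states the main results. Global and superlinear convergence are proved in Sections~\ref{sec:global} and~\ref{sec:super}, and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:concl} concludes.

\subsection{Notation and preliminaries}
We write $\norm\cdot$ for the Euclidean and spectral norms, $\fro\cdot$ for the Frobenius norm, $\ball(x,r)$ for an open ball, and $\vol$ for Lebesgue (outer) measure. For $h>0$, $Q(x,h)$ is the cube $h(m+[0,1)^d)$, $m\in\mathbb Z^d$, that contains $x$. We use the following facts.
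\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The operator $A=F+T$ and its inverse are maximally monotone. A maximally monotone operator has a closed graph and convex values, and its resolvent is everywhere defined and firmly nonexpansive \cite{BC}.
\item The range $\ran A$ lies between a convex set and its closure, so it differs from its interior by a null set. Moreover, $A^{-1}$ is locally bounded on that interior \cite[Chapter 12]{RW}.
\item A $\Lambda$-Lipschitz map $\R^d\to\R^d$ is differentiable almost everywhere and multiplies volumes by at most $\Lambda^d$.
\item There is an absolute constant $C_0$ such that, for every finite Borel measure $\mu$ on $\R^d$ and every $\lambda>0$,
\[
\vol\{x:\ \mu(\ball(x,r))\ge\lambda\vol\ball(x,r)\text{ for some }r>0\}\le C_0\,d\,\mu(\R^d)/\lambda .
\]
This is the Stein--Str\"omberg inequality \cite{SSt}. It passes from integrable functions to measures by mollification and Fatou's lemma.
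\end{enumerate}

\section{Generic regularity of the normal map}\label{sec:regular}
Multiplying \eqref{eq:problem} by a positive constant, we may normalize the Lipschitz constant.

\begin{assumption}\label{ass:main}
The operator $F$ is monotone and $\frac12$-Lipschitz continuous, and $T$ is maximally monotone.
\end{assumption}

This assumption is in force throughout. Let $P=(\Id+T)^{-1}$, and define the normal map \cite{Rob} and the residual by
\[
N(w)=F(Pw)+w-Pw,\qquad R(w)=N(w)-b .
\]
The map $N$ is $2$-Lipschitz and does not depend on $b$. The map $w\mapsto(Pw,N(w))$ is a bijection from $\R^d$ onto the graph of $A$, and
\begin{equation}\label{eq:inverse}
w=Pw-F(Pw)+N(w).
\end{equation}
Hence the solutions of \eqref{eq:problem} are the points $z^\star=Pw^\star$ with $R(w^\star)=0$, and $\dist(b,A(Pw))\le\norm{R(w)}$ for all $w$. An \emph{oracle call} consists of at most one evaluation of $P$ and one of $F$, so one call yields one value of $R$. We let $\rho_n$ denote the smallest value of $\norm R$ computed in the first $n$ calls.

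\begin{definition}
Let $\kappa\ge1$. The vector $b$ is \emph{$\kappa$-regular} if $R$ has a zero $w^\star$ and
\begin{equation}\label{eq:eb}
\min\{\norm{w-w^\star},1\}\le\kappa\norm{R(w)}\qquad\text{for all }w\in\R^d .
\end{equation}
\end{definition}

For regular $b$ the solution is unique, and a small residual bounds the distance to it. Our quantitative statements use the following model, in which $w^0$ is the initial point.

\begin{assumption}\label{ass:smoothed}
There are $b_0\in\R^d$, $\sigma\in(0,1]$, and $D\ge1$ such that $\emptyset\ne A^{-1}(b')\subseteq\ball(Pw^0,D)$ for all $b'\in\ball(b_0,2\sigma)$. The vector $b$ is uniformly distributed on $\ball(b_0,\sigma)$.
\end{assumption}

By (F2), every interior point $b_0$ of $\ran A$ admits such $\sigma$ and $D$. If the domain of $T$ is bounded, then all $b_0$ and $\sigma\le1$ are admissible, with any $D\ge1$ larger than its diameter.

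\begin{proposition}\label{prop:regular}
Suppose that Assumption~\ref{ass:smoothed} holds and let $\delta\in(0,1)$. With probability at least $1-\delta$, the vector $b$ is $\kappa$-regular for $\kappa=Cd^3D/(\sigma\delta)$, where $C$ is an absolute constant.
\end{proposition}
\begin{proof}
Let $s=\sigma/(dD)$, $r_0=\sigma/(2d^2)$, and $\Pi=(\Id+sA^{-1})^{-1}$. The map $\Pi$ is nonexpansive and has the convex fibers $\Pi^{-1}(b')=b'+sA^{-1}(b')$. Define the measure
\[
\mu(S)=\vol\Pi^{-1}\big(S\cap\ball(b_0,\sigma+\sigma/d)\big).
\]
All of these preimages lie in one ball of radius $\sigma+\sigma/d+sD=\sigma(1+2/d)$. Hence $\mu(\R^d)\le e^2\vol\ball(b_0,\sigma)$.

Fix $t>0$. Call $b\in\ball(b_0,\sigma)$ \emph{exceptional} if there are $b'$, $z\in A^{-1}(b)$, and $z'\in A^{-1}(b')$ with $\norm{b'-b}\le r_0$ and $\norm{z'-z}>t\norm{b'-b}$. In that case, pick $r\in(0,r_0]$ with $\norm{b'-b}\le r\le\norm{z'-z}/t$, and put $\bar r=2dr\le\sigma/d$.

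The preimage $K$ of the segment $[b,b']$ under $\Pi$ is compact. It is also connected, because $\Pi$ maps it continuously onto the segment with connected fibers. It contains $y=b+sz$ and $y'=b'+sz'$, and monotonicity gives $\norm{y'-y}\ge s\norm{z'-z}\ge str$. So $K$ contains at least $str/(2\bar r)=st/(4d)$ points whose distances from $y$ are $0,2\bar r,4\bar r,\dots$. The balls of radius $\bar r-r$ around these points are disjoint, and $\Pi$ maps them into $\ball(b,\bar r)$. Since $(1-r/\bar r)^d\ge\frac12$,
\[
\mu(\ball(b,\bar r))\ge\frac{st}{8d}\vol\ball(b,\bar r).
\]
By (F4), $b$ is exceptional with probability at most $8e^2C_0d^3D/(\sigma t)$. Choose $t$ so that this equals $\delta$.

Let $b$ be nonexceptional and $R(w^\star)=0$. If $\norm{R(w)}\le r_0$, then $\norm{Pw-Pw^\star}\le t\norm{R(w)}$, so $\norm{w-w^\star}\le(\frac32t+1)\norm{R(w)}$ by \eqref{eq:inverse}. Thus \eqref{eq:eb} holds with $\kappa=\max\{\frac32t+1,1/r_0\}$.
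\end{proof}

\begin{corollary}\label{cor:ae}
Almost every $b\in\ran A$ is $\kappa$-regular for some $\kappa$ and is such that $N$ is differentiable at $w^\star$. For such $b$, the matrix $J=\mathsf DN(w^\star)$ satisfies $\norm{Jv}\ge\norm v/\kappa$ for all $v$.
\end{corollary}
\begin{proof}
Cover the interior of $\ran A$ by countably many balls as in Assumption~\ref{ass:smoothed}, and let $\delta\to0$ in Proposition~\ref{prop:regular}. By (F3), $N$ maps its points of nondifferentiability to a null set. The last claim follows from \eqref{eq:eb} with $w=w^\star+tv$ and $t\to0$.
\end{proof}

\section{Algorithms for monotone inclusions}\label{sec:algs}
Both algorithms first try a fast step. If it misses a residual target, they fall back on Tseng's method, which in the present variables reads
\begin{equation}\label{eq:fbf}
z_0=Pw,\qquad w_i=z_i-F(z_i)+b,\qquad z_{i+1}=z_i-R(w_i).
\end{equation}
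We write $\FBF(w,\eps)$ for the first $w_i$ with $\norm{R(w_i)}\le\eps$. Neither algorithm uses $\kappa$, $\sigma$, $D$, or $\delta$.

\subsection{Safeguarded Broyden directions}
Algorithm~\ref{alg:broyden} uses the classical update of \cite{Bro}. The direction in Step~\ref{st:dir} always exists. Take the quasi-Newton direction, shortened if necessary, when $B_k$ is invertible, and take a vector in the kernel of $B_k$ otherwise. In both cases $s^k\neq0$.

\begin{algorithm}[ht]
\caption{\BRO}\label{alg:broyden}
\begin{algorithmic}[1]
\State Choose $w^0\in\R^d$ and set $B_0=I$
\For{$k=0,1,2,\dots$}
\State $r_k=\norm{R(w^k)}$; stop if $r_k=0$
\State\label{st:dir} Find $s^k$ and $t_k\in[0,1]$ with $B_ks^k=-t_kR(w^k)$ and $\norm{s^k}\le(k+1)r_k$,
\Statex\hspace{\algorithmicindent}such that $t_k=1$ or $\norm{s^k}=(k+1)r_k$
\State $y^k=R(w^k+s^k)-R(w^k)$; \ $B_{k+1}=B_k+(y^k-B_ks^k)(s^k)^\top/\norm{s^k}^2$
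\State $w^{k+1}=w^k+s^k$ if $\norm{R(w^k+s^k)}\le r_k/2$; otherwise $w^{k+1}=\FBF(w^k,r_k/2)$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:broyden}
For almost every $b\in\ran A$ and every $w^0$, \BRO{} either stops at a solution or satisfies $\rho_n^{1/n}\to0$.
\end{theorem}

\subsection{Randomized chord steps}
Algorithm~\ref{alg:zoom} estimates the Jacobian on a small cube and then reuses the estimate for $p$ steps on smaller and smaller cubes. Each step starts from a random point of the current cube. Given $\eta\in(0,\frac1{20}]$, set $p=\lceil(d+2)/\eta\rceil$, $\ell_1=1$, and, for $k\ge1$,
\begin{equation}\label{eq:param}
u_k=(k+1)^\eta,\qquad
\theta_k=2^{-\lceil(1/2-5\eta)\log_2(k+1)\rceil},\qquad
\ell_{k+1}=\theta_k^p\ell_k,\qquad
\eps_k=\ell_k/u_k^2 .
\end{equation}
The seeds $\xi^k=(\xi^k_0,\dots,\xi^k_{p-1})$ consist of uniform points of $[0,1)^d$, independent of each other and of $b$. The symbol $B^\dagger$ denotes the pseudoinverse. Outside the safeguard, an iteration uses at most $p+d+1$ calls.

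\begin{algorithm}[ht]
\caption{\ZOOM}\label{alg:zoom}
\begin{algorithmic}[1]
\State Choose $w^0\in\R^d$ and set $w^1=\FBF(w^0,\eps_1)$
\For{$k=1,2,\dots$}
\State $\hat w_0=w^k$
\For{$i=0,\dots,p-1$}
\State\label{st:sample} $h_i=\theta_k^i\ell_k$; \ $x_i=(\text{lower corner of }Q(\hat w_i,h_i))+h_i\xi^k_i$
\If{$i=0$}
\State\label{st:flip} For $j=1,\dots,d$, let $x^{(j)}=x_0\pm\frac12h_0e_j$ be the choice that lies in $Q(\hat w_0,h_0)$
\State Define $B$ by $B(x^{(j)}-x_0)=R(x^{(j)})-R(x_0)$ for $j=1,\dots,d$
\EndIf
\State $\hat w_{i+1}=x_i-B^\dagger R(x_i)$
\EndFor
\State $w^{k+1}=\hat w_p$ if $\norm{\hat w_p-w^k}\le\ell_k$ and $\norm{R(\hat w_p)}\le\eps_{k+1}$;
\Statex\hspace{\algorithmicindent}otherwise $w^{k+1}=\FBF(w^k,\eps_{k+1})$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:zoom}
Let $\eta\in(0,\frac1{20}]$. There is a constant $c$, depending only on $\eta$, such that \ZOOM{} has the following properties.
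\begin{enumerate}
\item Suppose that Assumption~\ref{ass:smoothed} holds and let $\delta\in(0,1)$. With probability at least $1-\delta$,
\begin{equation}\label{eq:rate}
\rho_n\le n^{-(1/2-6\eta)n}\qquad\text{for all }n\ge\Big(\frac{2dD}{\sigma\delta}\Big)^{c}.
\end{equation}
\item For almost every $b\in\ran A$, almost surely, $\rho_n\le n^{-(1/2-6\eta)n}$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{remark}
Fix a constant $c'>2$, and choose $\eta$ with $c'(\frac12-6\eta)>1$. Inverting \eqref{eq:rate} shows that, with probability at least $1-\delta$, every accuracy $\eps\le e^{-e}$ is reached within
\[
\operatorname{poly}(d,D,1/\sigma,1/\delta)+c'\,\frac{\log(1/\eps)}{\log\log(1/\eps)}
\]
oracle calls. The degree of the polynomial depends only on $c'$. The accuracy refers to the perturbed problem, so this does not conflict with worst-case lower bounds.
\end{remark}

\subsection{Worst-case guarantee and optimality}
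On the exceptional right-hand sides, both algorithms keep the order of convergence of the extragradient method.

\begin{theorem}\label{thm:global}
Let $b\in\ran A$. For \BRO{}, and for \ZOOM{} with arbitrary seeds, $(Pw^k)$ reaches or converges to a solution of \eqref{eq:problem}, and $\rho_n=O(n^{-1/2})$.
\end{theorem}

The exponent $1/2$ in Theorem~\ref{thm:zoom} is the best possible.

\begin{theorem}\label{thm:lower}
Let $d\ge1$ and $T=0$. Consider any randomized method that, given $b$, adaptively evaluates $F$ at points $x_1,x_2,\dots$. There is a $\frac14$-strongly monotone and $\frac12$-Lipschitz gradient mapping $F$ such that, for almost every $b$, almost surely,
\[
\min_{j\le n}\norm{F(x_j)-b}\ge n^{-(1/2+o(1))n}\qquad\text{as }n\to\infty .
\]
This remains true if each evaluation also returns all derivatives of $F$ that exist at the query point.
\end{theorem}

An output that has not been queried can be counted as one more query, so the bound also covers such outputs.

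\section{Global convergence}\label{sec:global}
We begin with the cost of the safeguard. The Fej\'er inequality below is due to Tseng \cite{Tse}.

\begin{lemma}\label{lem:fbf}
Let $z^\star$ solve \eqref{eq:problem}, let $\Delta=\norm{Pw-z^\star}$, and let $\eps>0$. The following hold, with absolute constants in the $O$-terms.
\begin{enumerate}
\item $w'=\FBF(w,\eps)$ is found in $O(1+\Delta^2/\eps^2)$ calls, and $\norm{Pw'-z^\star}\le\Delta+2\eps$.
\item If $b$ is $\kappa$-regular and $\bar\kappa=\kappa(2+\Delta)$, then $O\big(\bar\kappa^2\log(2+\bar\kappa\norm{R(w)}/\eps)\big)$ calls suffice.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar z_i=Pw_i$. Then $R(w_i)=z_i-\bar z_i+F(\bar z_i)-F(z_i)$, so
\[
\tfrac12\norm{z_i-\bar z_i}\le\norm{R(w_i)}\le\tfrac32\norm{z_i-\bar z_i}.
\]
Monotonicity of $A$ gives $\inner{R(w_i)}{\bar z_i-z^\star}\ge0$. Therefore
\begin{align}
\norm{z_{i+1}-z^\star}^2
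&\le\norm{z_i-z^\star}^2-\norm{z_i-\bar z_i}^2+\norm{F(\bar z_i)-F(z_i)}^2\notag\\
&\le\norm{z_i-z^\star}^2-\tfrac13\norm{R(w_i)}^2.\label{eq:fejer}
\end{align}
Summing over $i$, and using $\norm{\bar z_i-z_i}\le2\eps$ at termination, proves (i).

For (ii), note that $w^\star=z^\star-F(z^\star)+b$, so $\norm{w_i-w^\star}\ge\frac12\norm{z_i-z^\star}$. As $\norm{z_i-z^\star}\le\Delta$, \eqref{eq:eb} gives $\norm{z_i-z^\star}\le\bar\kappa\norm{R(w_i)}$. Similarly, $\Delta\le\norm{w-w^\star}$ gives $\Delta\le\bar\kappa\norm{R(w)}$. By \eqref{eq:fejer},
\[
\norm{R(w_i)}^2\le3\norm{z_i-z^\star}^2\le3\bar\kappa^2\norm{R(w)}^2\big(1-1/(3\bar\kappa^2)\big)^i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
For \BRO{}, put $\eps_{k+1}=r_k/2$ and $\omega_k=(k+1)r_k$. For \ZOOM{}, put $\omega_k=\ell_k$. In both cases $\norm{R(w^k)}\le\eps_k$ and $\eps_{k+1}\le\eps_k/2$ for $k\ge1$, and $(\omega_k)$ is summable. An accepted fast step has length at most $\omega_k$. Together with Lemma~\ref{lem:fbf}(i), this gives
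\begin{equation}\label{eq:quasi}
\norm{Pw^{k+1}-z^\star}\le\norm{Pw^k-z^\star}+\omega_k+2\eps_{k+1}
\end{equation}
for every solution $z^\star$. Thus $(Pw^k)$ is bounded and its distance to each solution converges. Its cluster points are solutions, since $N(w^k)\in A(Pw^k)$ and $N(w^k)\to b$. Hence it converges.

Let $\eps>0$ be small. Only $O(\log(1/\eps))$ iterations start before a residual of at most $\eps$ is seen. Until then, the safeguard in iteration $k$ uses $O(1+\max\{\eps,\eps_{k+1}\}^{-2})$ calls. The targets decrease geometrically, and only the last one can be below $\eps$. So the total is $O(\eps^{-2})$.
\end{proof}

\section{Superlinear convergence}\label{sec:super}
\subsection{Proofs regarding \BRO}
The argument uses the Frobenius-norm analysis of \cite{BDM} in an averaged form, as in \cite{LF}. It needs differentiability at the single point $w^\star$ and no modulus for it.

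\begin{proof}[Proof of Theorem~\ref{thm:broyden}]
Let $b$, $\kappa$, and $J$ be as in Corollary~\ref{cor:ae}, and suppose that the method does not stop. Then $s^k\to0$, and $\norm{w^k-w^\star}\le\kappa r_k$ for large $k$. Define
\[
E_k=B_k-J,\qquad\alpha_k=\frac{\norm{E_ks^k}}{\norm{s^k}},\qquad\nu_k=\frac{\norm{y^k-Js^k}}{\norm{s^k}}\le4 .
\]
The update reads
\[
E_{k+1}=E_k\Big(I-\frac{s^k(s^k)^\top}{\norm{s^k}^2}\Big)+\frac{(y^k-Js^k)(s^k)^\top}{\norm{s^k}^2}.
\]
The two terms are orthogonal in the Frobenius inner product, so
\begin{equation}\label{eq:frob}
\fro{E_{k+1}}^2=\fro{E_k}^2-\alpha_k^2+\nu_k^2 .
\end{equation}
Differentiability at $w^\star$ gives $\norm{y^k-Js^k}=o(r_k+\norm{s^k})$. Thus $\nu_k=o(1)$ along the indices with $\norm{s^k}\ge r_k/10$. At the other indices $t_k=1$, and so $\alpha_k\ge r_k/\norm{s^k}-2\ge8\ge2\nu_k$. In all cases $\nu_k^2\le\alpha_k^2/4+o(1)$. Summing \eqref{eq:frob} yields $\sum_{k<K}(\alpha_k^2+\nu_k^2)=o(K)$.

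Fix $\tau\in(0,1/(8\kappa)]$. All but $o(K)$ of the indices $k<K$ satisfy $\alpha_k,\nu_k\le\tau$ and $k+1>2\kappa$. For such an index,
\[
\norm{s^k}/\kappa\le\norm{Js^k}\le r_k+\tau\norm{s^k},
\]
so $\norm{s^k}\le2\kappa r_k$, which forces $t_k=1$. Then
\[
\norm{R(w^k+s^k)}=\norm{y^k-B_ks^k}\le2\tau\norm{s^k}\le4\kappa\tau r_k\le r_k/2,
\]
and the step is accepted. The residual decreases at every other index too, so $\limsup_K r_K^{1/K}\le4\kappa\tau$. As $\tau$ is arbitrary, $r_K^{1/K}\to0$. By Lemma~\ref{lem:fbf}(ii) and \eqref{eq:quasi}, the number of calls per iteration is bounded, and the claim follows.
\end{proof}

\subsection{Proofs regarding \ZOOM}
The proof has three steps. We first define, in terms of $N$ alone, when a point is good for iteration $k$, and we show that the fast step succeeds if $w^\star$ is good. We then show that a uniformly distributed point is rarely bad. Finally, we transfer this estimate to the law of $w^\star$.

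Let $J_k(w)$ be the average of $\mathsf DN$ over $Q(w,\ell_k)$. Fix $k$ and the seeds $\xi^k$, and abbreviate
\[
u=u_k,\qquad\tau=\theta_k/u^4,\qquad h_i=\theta_k^i\ell_k .
\]
Since $\theta_{k+1}^p\le(k+2)^{-p/4}\le u^{-5}$, we obtain from \eqref{eq:param} that
\begin{equation}\label{eq:scales}
\ell_{k+2}\le\tau h_i/u\quad(0\le i<p),\qquad\tau^{-2}\le4(k+1)^{1-2\eta}.
\end{equation}
Given $w\in\R^d$, let $x_i$ and $x^{(j)}$ be the points that Steps~\ref{st:sample} and~\ref{st:flip} produce when every $\hat w_i$ is replaced by $w$. Let $J=J_k(w)$ and $\varphi(x)=N(x)-Jx$, which is $4$-Lipschitz. Let $v$ be a unit vector that minimizes $\norm{Jv}$, chosen once for each cube $Q(w,\ell_k)$. For $\lambda\in\{1,2\}$, call $w$ \emph{$\lambda$-good} if
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $\dist(w,\partial Q(w,h_i))>\lambda h_i/u$ for $0\le i<p$;
\item $\norm{\varphi(x_i)-\varphi(w)}\le\tau h_i/\lambda$ for $0\le i<p$;
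\item $\norm{\varphi(x)-\varphi(x_0)}\le\tau h_0/\lambda$ for $x\in\{x^{(1)},\dots,x^{(d)},\,w+(h_0/u)v\}$.
\end{enumerate}
Set $Y_k(w)=0$ if every point of $Q(w,\ell_{k+2})$ is $1$-good, and $Y_k(w)=1$ otherwise. Thus $Y_k$ depends only on this cube and on $\xi^k$. In particular, it does not depend on $b$.

\begin{lemma}\label{lem:success}
Suppose that $b$ is $\kappa$-regular, $u_k\ge8\kappa d$, and $Y_k(w^\star)=0$. Then iteration $k$ accepts $\hat w_p$.
\end{lemma}
\begin{proof}
We use (G1)--(G3) at $w=w^\star$ with $\lambda=1$. By \eqref{eq:eb}, $\norm{w^k-w^\star}\le\kappa\eps_k\le h_0/u$. By (G1), the algorithm therefore selects the cube $Q(w^\star,h_0)$. By (G3), each column of $B-J$ has norm at most $2\tau$, so $\norm{B-J}\le2\sqrt d\,\tau$.

For $t=h_0/u\le1$, the bound \eqref{eq:eb}, (G2), and (G3) give
\[
t/\kappa\le\norm{R(w^\star+tv)}\le t\norm{Jv}+2\tau h_0 .
\]
The smallest singular value of $B$ is hence at least $1/\kappa-2\tau u-2\sqrt d\,\tau\ge1/(2\kappa)$.

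Suppose that step $i$ uses the cube $Q(w^\star,h_i)$. Since $R(x_i)=J(x_i-w^\star)+\varphi(x_i)-\varphi(w^\star)$,
\begin{align*}
\norm{\hat w_{i+1}-w^\star}
&=\norm{B^{-1}\big[(B-J)(x_i-w^\star)-\varphi(x_i)+\varphi(w^\star)\big]}\\
&\le2\kappa(2d+1)\tau h_i\le u\tau h_i=h_{i+1}/u^3 .
\end{align*}
If $i+1<p$, then (G1) shows that the next step uses $Q(w^\star,h_{i+1})$. By induction, $\norm{\hat w_p-w^\star}\le\ell_{k+1}/u^3$. As $u\ge8$ and $u_{k+1}\le2u$, we get $\norm{R(\hat w_p)}\le2\ell_{k+1}/u^3\le\eps_{k+1}$ and $\norm{\hat w_p-w^k}\le\ell_k$.
\end{proof}

The next lemma is a Poincar\'e inequality that involves only averages of the Jacobian. It matters that the Jacobian itself does not appear, because its oscillation at very fine scales need not be small.

\begin{lemma}\label{lem:osc}
Let $\varphi:\R^d\to\R^d$ be $4$-Lipschitz, and let a cube $Q$ of side $h$ be divided into cubes of side $s$. Let $G(x)$ be the average of $\mathsf D\varphi$ over the small cube containing $x$. Let $x$ be uniform on $Q$. Suppose that $x'\in Q$ either differs from $x$ only in one fixed coordinate, or is uniform and independent of $x$. Then
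\[
\E\norm{\varphi(x')-\varphi(x)}^2\le2dh^2\,\E\fro{G(x)}^2+128d^3s^2 .
\]
\end{lemma}
\begin{proof}
Suppose that $x$ and $x'$ differ only in coordinate $j$. At each of the two points, replace $\varphi$ by its average over the lower face, in direction $j$, of the small cube containing that point. Each replacement costs at most $4\sqrt d\,s$. The two face averages differ by $\pm s$ times the sum of the vectors $Ge_j$ over the small cubes between the faces. The norm of this difference is at most the integral of $\norm{Ge_j}$ along the segment of $Q$ through $x$ in direction $e_j$. By Jensen's inequality,
\[
\big(\E\norm{\varphi(x')-\varphi(x)}^2\big)^{1/2}\le8\sqrt d\,s+h\big(\E\norm{G(x)e_j}^2\big)^{1/2}.
\]
In the independent case, pass from $x$ to $x'$ one coordinate at a time. Every intermediate point is uniform on $Q$, so we may add the $d$ estimates. In both cases the root mean square is at most $8d^{3/2}s+h\sqrt d\,(\E\fro{G(x)}^2)^{1/2}$. Squaring proves the claim.
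\end{proof}

From here on, $c_1$ and $\Lambda$ denote quantities bounded by a polynomial in $d$ and $1/\eta$.

\begin{lemma}\label{lem:onestep}
Let $w$ be uniform on a cube $Q$ of the grid of side $\ell_k$, independently of $\xi^k$. Then
\[
\Prob(Y_k(w)=1)\le c_1\big((k+1)^{-\eta}+(k+1)^{1-2\eta}V\big),\qquad V=\E\fro{J_{k+2}(w)-J_k(w)}^2 .
\]
\end{lemma}
\begin{proof}
Taking $c_1\ge8\sqrt d$, we may assume that $u\ge8\sqrt d$. All points of $Q(w,\ell_{k+2})$ share the same $x_i$, $x^{(j)}$, $J$, and $v$. By \eqref{eq:scales}, they lie within distance $\sqrt d\,\tau h_i/u\le\tau h_i/8$ of $w$. As $\varphi$ is $4$-Lipschitz, $Y_k(w)=0$ whenever $w$ is $2$-good. We therefore bound the probability that $w$ is not $2$-good.

Condition (G1) fails with probability at most $4pd/u$. For the other conditions, apply Lemma~\ref{lem:osc} with $s=\ell_{k+2}$, so that $G=J_{k+2}-J_k$. Given $Q(w,h_i)$, the points $w$ and $x_i$ are independent and uniform on that cube. Averaging over these cubes and using \eqref{eq:scales}, we get
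\[
\E\norm{\varphi(x_i)-\varphi(w)}^2\le h_i^2\big(2dV+128d^3\tau^2/u^2\big).
\]
The same bound, with $i=0$, holds for the pairs $(x_0,x^{(j)})$. It also holds for the pair $(x_0,w+(h_0/u)v)$ when the expectation is restricted to the event (G1). Indeed, on that event the second point lies in $Q$; its density there is at most the uniform one, and it is independent of $x_0$. By Markov's inequality, each of these $p+d+1$ conditions contributes at most $8dV/\tau^2+512d^3/u^2$ to the failure probability. The claim now follows from \eqref{eq:scales}.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $S(w)=\sum_{k\ge1}(k+1)^{-1+\eta/2}Y_k(w)$. If $w$ is uniform on a cube of the unit grid, independently of the seeds, then $\Prob(S(w)>t)\le2e^{-t/(2\Lambda)}$ for all $t>0$.
\end{lemma}
\begin{proof}
Let $X_k=(k+1)^{-1+\eta/2}Y_k(w)\le1$. It is measurable with respect to the $\sigma$-field $\mathcal G_k$ generated by $Q(w,\ell_{k+2})$ and $\xi^1,\dots,\xi^k$. For $i\ge k+2$, condition further on $Q(w,\ell_i)$ and apply Lemma~\ref{lem:onestep}. This gives
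\[
\E[X_i\mid\mathcal G_k]\le c_1(i+1)^{-1-\eta/2}+c_1\E\big[\fro{J_{i+2}(w)-J_i(w)}^2\mid\mathcal G_k\big].
\]
The sequence $(J_i(w))$ is a martingale with $\fro{J_i}^2\le4d$. By orthogonality of its increments, the last conditional expectations sum to at most $8d$ over $i\ge k+2$. Therefore
\[
\E\Big[\sum_{i\ge k}X_i\Bigm|\mathcal G_k\Big]\le\Lambda:=2+c_1(2/\eta+8d)\qquad\text{for all }k .
\]
We conclude by the classical energy inequality \cite{Gar}. For $m\ge1$,
\[
S^m\le m!\sum_{k_1\le\dots\le k_m}X_{k_1}\cdots X_{k_m}.
\]
Summing out $k_m,k_{m-1},\dots$ in turn, each time conditioning on the $\sigma$-field of the preceding index, gives $\E S^m\le m!\Lambda^m$. Hence $\E e^{S/(2\Lambda)}\le2$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zoom}]
Call a quantity \emph{polynomial} if it is at most a power of $2dD/(\sigma\delta)$ with an exponent that depends only on $\eta$. By Proposition~\ref{prop:regular}, with probability at least $1-\delta/2$, the vector $b$ is $\kappa$-regular for a polynomial $\kappa$.

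\emph{Change of measure.} By \eqref{eq:inverse}, the zeros of $R$, for all $b\in\ball(b_0,\sigma)$, lie in one ball $W$ of radius $\frac32D+\sigma$. This ball meets at most $(7D)^d$ cubes of the unit grid. Fix the seeds. If $R$ has a zero with $S(w^\star)>t$, then $b\in N(W\cap\{S>t\})$. By (F3), this event has probability at most
\[
2^d\vol(W\cap\{S>t\})/\vol\ball(b_0,\sigma).
\]
Now average over the seeds, and use Lemma~\ref{lem:exp} and $\vol\ball(b_0,\sigma)\ge(2\sigma/\sqrt d)^d$. The probability of the event is at most
\[
2\big(7\sqrt d\,D/\sigma\big)^d\,e^{-t/(2\Lambda)},
\]
which is at most $\delta/2$ for a polynomial $t$. So, with probability at least $1-\delta$, $b$ is $\kappa$-regular and $S(w^\star)\le t$. We work on this event.

\emph{Number of calls.} By Lemma~\ref{lem:success}, the safeguard runs in at most
\[
(8\kappa d)^{1/\eta}+t(K+1)^{1-\eta/2}
\]
of the first $K$ iterations. By Lemma~\ref{lem:fbf}(i) and \eqref{eq:quasi}, the initialization costs $O(D^2)$ calls, and $\norm{Pw^k-z^\star}\le D+6$ for all $k$. Moreover, $\eps_k/\eps_{k+1}\le4(2\sqrt{k+1})^p$. By Lemma~\ref{lem:fbf}(ii), a safeguard run in iteration $k$ thus costs at most a polynomial quantity times $\log(k+1)$. Consequently, $w^{K+1}$ is found within
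\[
(p+d+1)K+C(K+1)^{1-\eta/2}\log(K+1)
\]
calls, where $C$ is polynomial. Beyond a polynomial threshold for $K$, this is at most $(p+d+2)K\le(1+\eta)pK$.

\emph{Rate.} Given $n$ beyond a polynomial threshold, let $x=n/((1+\eta)p)$ and $K=\lfloor x\rfloor$. By \eqref{eq:param},
\[
\rho_n\le\eps_{K+1}\le\ell_{K+1}\le((K+1)!)^{-p(1/2-5\eta)} .
\]
Since $\log((K+1)!)\ge x\log(x/e)$ for $x\ge e$, we obtain, for $n\ge(2ep)^{1/\eta}$,
\[
\log\frac1{\rho_n}\ge\frac{1/2-5\eta}{1+\eta}\,n\log\frac n{2ep}
\ge\Big(\frac12-\frac{11}2\eta\Big)(1-\eta)\,n\log n\ge\Big(\frac12-6\eta\Big)n\log n .
\]
This proves (i). For (ii), cover the interior of $\ran A$ by countably many balls as in Assumption~\ref{ass:smoothed}, let $\delta\to0$, and apply Fubini's theorem.
\end{proof}

\section{A matching lower bound}\label{sec:lower}
We construct a random operator whose slopes form a martingale with increments of size about $k^{-1/2}$. The increments are placed at scales so well separated that a query typically reveals only one of those that matter.

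\begin{proof}[Proof of Theorem~\ref{thm:lower}]
It suffices to treat $d=1$, since $F$ can act as $x\mapsto x/2$ in the remaining coordinates.

\emph{The random operator.} Put $\psi(t)=\min\{t,1-t\}$, $\lambda_1=1$, and
\[
\beta_k=\frac1{4\sqrt k\log(k+2)},\qquad m_k=2\lceil\sqrt k\log^4(k+2)\rceil,\qquad\lambda_{k+1}=\lambda_k/m_k .
\]
To each closed interval $I=[a,a+\lambda_k]$ of the grid $\lambda_k\mathbb Z$, attach an independent variable $\zeta_I$, uniform on $[-1,1]$. Start with $H_1(y)=3y$. If $H_k$ is affine on $I$ with slope $3+\gamma_I$, where $|\gamma_I|<1$, define
\[
H_{k+1}(y)=H_k(y)+\beta_k(1-\gamma_I^2)\,\zeta_I\,\lambda_k\,\psi\big((y-a)/\lambda_k\big),\qquad y\in I .
\]
Since $m_k$ is even, $H_{k+1}$ is affine on the intervals of the next grid. Its slopes there are $3+\gamma'$, where
\begin{equation}\label{eq:product}
1\pm\gamma'=(1\pm\gamma_I)\big(1\pm\varsigma\beta_k\zeta_I(1\mp\gamma_I)\big),
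\end{equation}
with $\varsigma=1$ on the left half of $I$ and $\varsigma=-1$ on the right half. As $\beta_k\le\frac14$, we again have $|\gamma'|<1$. The functions $H_k$ converge uniformly to a function $H$ with difference quotients in $[2,4]$, and $H=H_k$ on $\lambda_k\mathbb Z$. Let $F=H^{-1}$. It is $\frac14$-strongly monotone and $\frac12$-Lipschitz.

\emph{The right-hand side.} For $b$ on none of the grids, let $I_k$ be the interval of level $k$ that contains $b$, and let $t_k\in(0,1)$ be the relative position of $b$ in it. If $b$ is uniform on $[j,j+1]$ with $j\in\mathbb Z$, then each $t_k$ is uniform. Hence almost every $b$ satisfies
\begin{equation}\label{eq:digits}
\psi(t_k)\ge k^{-2}\text{ for large }k,\qquad\{k:\psi(t_k)<\log^{-2}(k+2)\}\text{ has density zero}.
\end{equation}
The first property follows from the Borel--Cantelli lemma. The second follows from Kronecker's lemma, since $\sum_k k^{-1}\log^{-2}(k+2)<\infty$.

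Fix such a $b$. Also fix the internal randomness of the method and all $\zeta_I$ with $b\notin I$. Write $\zeta_k=\zeta_{I_k}$ and $\gamma_k=\gamma_{I_k}$, and let $\mathcal F_k$ be generated by $\zeta_1,\dots,\zeta_{k-1}$. By \eqref{eq:product}, each of $1\pm\gamma_k$ is a product of factors $1+\chi_j$, where the $\chi_j$ are martingale differences with $|\chi_j|\le2\beta_j\le\frac12$. As $\sum_j\beta_j^2<\infty$, both products converge to positive limits. Thus
\begin{equation}\label{eq:positive}
\inf_k\,(1-\gamma_k^2)>0\quad\text{almost surely}.
\end{equation}

\emph{Progress of the method.} The closed interval $H(I_k)$ and the restriction of $F$ to its complement are $\mathcal F_k$-measurable. Define
\[
K_0=1,\qquad K_n=\inf\{k>K_{n-1}:x_n\notin H(I_k)\}.
\]
For $k\ge1$, let $n(k)$ be the index $n$ with $K_{n-1}\le k<K_n$. All queries before $x_{n(k)}$ lie outside $H(I_k)$, so their answers, including any derivatives, are determined by $\mathcal F_k$. Simulating the method up to its first query with $K_n>k$ therefore shows that $n(k)$ and $x_{n(k)}$ are $\mathcal F_k$-measurable.

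Let $Z_k$ be the indicator of the event $x_{n(k)}\in H(I_{k+1})$. Then $Z_k=0$ exactly when $k+1=K_{n(k)}$. The interval $H(I_{k+1})=H_{k+1}(I_{k+1})$ has length at most $4\lambda_{k+1}$ and contains the point
\[
H_{k+1}(b)=H_k(b)+\beta_k(1-\gamma_k^2)\lambda_k\psi(t_k)\,\zeta_k .
\]
Since $\zeta_k$ is uniform and independent of $\mathcal F_k$,
\[
\E[Z_k\mid\mathcal F_k]\le\frac{4}{m_k\beta_k(1-\gamma_k^2)\psi(t_k)}\le\frac{8}{(1-\gamma_k^2)\,\psi(t_k)\log^3(k+2)} .
\]
By \eqref{eq:digits} and \eqref{eq:positive}, these conditional probabilities tend to zero along a set of density one. The strong law for bounded martingale differences then gives $\sum_{k<K}Z_k=o(K)$ almost surely. So the number of $n\ge1$ with $K_n\le K$ is $(1-o(1))K$. In other words, every $K_n$ is finite and $K_n/n\to1$.

\emph{Conclusion.} We have $F(x_n)\notin I_{K_n}$, and hence $|F(x_n)-b|\ge\lambda_{K_n}\psi(t_{K_n})>0$. Furthermore,
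\[
\log(1/\lambda_K)=\sum_{k<K}\log m_k=\big(\tfrac12+o(1)\big)K\log K .
\]
Together with \eqref{eq:digits}, this gives $|F(x_n)-b|\ge n^{-(1/2+o(1))n}$, and the same bound follows for the minimum over the first $n$ queries. By Fubini's theorem, almost every realization of $F$ has the stated property.
\end{proof}

\section{Conclusions}\label{sec:concl}
For finite-dimensional monotone inclusions with a Lipschitz forward operator, superlinear convergence needs no regularity assumption once a null set of right-hand sides is excluded. Safeguarded Broyden directions already achieve it. The best universal rate is $n^{-n/2}$, up to an arbitrarily small change in the exponent, and under a random linear perturbation it sets in after polynomially many oracle calls.

The results concern oracle complexity in exact arithmetic. We have not optimized the polynomial in Theorem~\ref{thm:zoom}, whose degree grows as $\eta\to0$, and we make no claim about practical performance. It remains open whether Broyden's method or Anderson acceleration attains the exponent $1/2$, and whether the dependence on $1/\sigma$ can be made logarithmic. Monotonicity enters only through the safeguard and the regularity results of Section~\ref{sec:regular}, so extensions to nonmonotone problems are another natural direction.

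\end{document}
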